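\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{itheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\lci}{\mathrm{lci}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\smk}{\mathbf{Sm}_k}
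\newcommand{\Proj}{\mathbf{Proj}}
\newcommand{\Op}{\mathbf{OP}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\CK}{CK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator*{\colim}{colim}

\title[Operations over an arbitrary field]{Operations in oriented cohomology theories over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all operations, additive or not, in algebraic cobordism, Chow groups, connective $K$-theory and the other free theories over a field of any characteristic. No prime is inverted. An operation is the same thing as its action on products of projective spaces, as Vishik proved in characteristic zero. Hence the operations do not depend on the field, and the Merkurjev--Vishik description of operations in connective $K$-theory holds in every characteristic. In place of resolution of singularities, we show that cobordism classes on smooth affine varieties are induced from Hilbert schemes of points, and we compute the stable motive of these schemes using recent work of Bachmann and Hopkins.
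\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$ of arbitrary characteristic, and let $\smk$ be the category of smooth quasi-projective $k$-varieties. By \emph{algebraic cobordism} we mean the theory $\Omega^n(X)=\MGL^{2n,n}(X)$. In characteristic zero it is the theory of Levine and Morel \cite{LM}, \cite{Le}. Its coefficient ring is the Lazard ring $\LL$, and each graded $\LL$-module $A$ defines a \emph{free theory}
\[
A^*(X)=\Omega^*(X)\otimes_{\LL}A.
\]
The main examples are:

\smallskip
\noindent $\bullet$ the \emph{Chow groups} $\CH^*$, with any coefficients;

\noindent $\bullet$ \emph{graded} and \emph{connective $K$-theory}, for $A=\Z[t,t^{-1}]$ and $A=\Z[t]$;

\noindent $\bullet$ the \emph{Brown--Peterson theory} and the \emph{Morava $K$-theories}.
\smallskip

An \emph{operation} $A^n\to B^m$ is a morphism of contravariant functors from $\smk$ to sets. Let $\Proj\subset\smk$ be the subcategory of products of projective spaces, with the morphisms generated under composition and product by projections, diagonals, permutations of factors, coordinate linear embeddings and Segre embeddings. A morphism between the restrictions of two functors to $\Proj$ will be called a \emph{transformation}. On $\Proj$ a free theory takes the values $A[x_1,\dots,x_l]/(x_i^{m_i+1})$, and the morphisms act through the formal group law. So a transformation is a purely algebraic object, which does not involve $k$.

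For $k$ of characteristic zero, Vishik proved that every transformation between free theories extends to a unique operation (\cite{Vi1} in the additive case, \cite[Theorem 5.1]{Vi2} in general). This theorem is the source of the Adams operations in cobordism \cite{Vi1}, of the symmetric operations for all primes \cite{Vi3}, and of Sechin's Chern classes for Morava $K$-theories \cite{Se}. Merkurjev and Vishik \cite{MV} used it to determine the additive, multiplicative and stable operations in connective $K$-theory $\CK^*$. Its proof is an induction on dimension which needs resolution of singularities at every step.

In characteristic $p$, the Steenrod operations modulo $p$ were constructed by Primozic \cite{Pr} and by Annala and Elmanto \cite{AE}. Very recently Bachmann and Hopkins \cite{BH} computed the motives of the Eilenberg--Mac Lane spaces at the characteristic and proved the Hopkins--Morel isomorphism. Their computation describes the operations in motivic cohomology that are given by maps of motivic spaces. An operation in the above sense is not a priori of this kind, and we know of no earlier version of Vishik's theorem in positive characteristic. Our main result is that it holds there in full.

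\begin{itheorem}
Let $k$ be any field and $A^*$ a free theory. Let $B$ be a graded component of a free theory, or the functor $E^{a,b}$ for an $\MGL$-module $E$. Then every transformation $A^n\to B$ on products of projective spaces extends to a unique operation on $\smk$.
\end{itheorem}

Thus the operations between free theories, and the identities among them, are the same over all fields. All the operations listed above exist in characteristic $p$, including those attached to the prime $p$. For the group $\Op^{n,n}_R$ of $R$-linear operations on $\CK^n\otimes R$, we get the following extension of the results of \cite{MV}.

\begin{itheorem}
Over any field and for $n\geq 1$, we have $\Op^{n,n}_{\widehat\Z}\simeq x\widehat\Z[[x]]$, and there is an exact sequence
\[
0\to x\Z[[x]]\to \Op^{n,n}_{\Z}\to(\widehat\Z/\Z)^{n-1}\to 0.
\]
\end{itheorem}

The proof does not follow Vishik's induction. We construct smooth varieties that carry universal cobordism classes and then compute their motives. The first step rests on the following statement.

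\begin{itheorem}
Let $X$ be a smooth affine variety over any field and $n\geq0$. Then $\Omega^n(X)$, and hence $\CH^n(X)$, is generated by the classes $\pi_*(c_1(L)^n)$, where $\pi:Z\to X$ is a finite flat local complete intersection morphism and $L$ is a line bundle on $Z$.
\end{itheorem}

In characteristic zero, Koll\'ar and Voisin \cite{KV} proved that cycles on smooth projective varieties are flat push-forwards of products of divisors; see \cite{Hu} for cobordism. Annala \cite{An} compared quasi-smooth and smooth cycles after inverting the characteristic. As in \cite{KV}, we recover a subscheme from the exceptional divisor of its blow-up. We also use a variant of the projection arguments of Chow and Quillen.

The universal varieties are Hilbert schemes of finite local complete intersections. By \cite{EHKSY} and \cite{BEHKSY}, they approximate infinite loop spaces of $\MGL$-modules. Hopkins conjectured that the infinite loop spaces of $\MGL$ have pure Tate motives \cite[Conjecture 1.6]{BEHKSY}, in analogy with Wilson's theorem \cite{Wi}. A solution by Bachmann and Hopkins is reported and used in characteristic zero in \cite{ABH}. We need the statement in all characteristics and with explicit generators, so we include a proof for the spaces that occur (Theorem \ref{purity}). From the preprint \cite{BH} we use only the $p$-primary parts of Theorems \ref{HM} and \ref{EM} below. We also use Vishik's theorem over $\Q$, through a specialization argument in the spirit of \cite{Pr}.

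Here is the plan of the article. Section 2 collects the facts on cobordism that we need. In Section 3 we replace projective morphisms from local complete intersections by finite ones. In Section 4 we show that these account for all classes on an affine variety. The motive of the Hilbert schemes is computed in Section 5, and the operations are classified in Section 6.

\section{Algebraic cobordism}

\subsection{Conventions}
Schemes are quasi-projective over $k$. All our functors take disjoint unions to products, so we assume smooth varieties to be connected. A \emph{Jouanolou device} of $X$ is a torsor $\widetilde X\to X$ under a vector bundle with $\widetilde X$ affine. It always exists, it is a motivic equivalence, and each morphism from an affine scheme to $X$ lifts to it.

An \emph{lci scheme} is an equidimensional local complete intersection over $k$. The theory $\MGL$ is defined on singular schemes as well, and it has push-forwards for projective local complete intersection morphisms \cite{DJK}. They are functorial and satisfy the projection formula and Tor-independent base change. The class of an effective Cartier divisor $D$ is $c_1(\cO(D))$. If $Z$ is an lci scheme, $X$ is smooth and $f:Z\to X$ is projective, we write $[Z]=f_*(1)\in\Omega^*(X)$.

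A \emph{cover} of a smooth variety $X$ is a finite morphism to $X$ from an lci scheme of dimension $\dim X$. Covers are flat. They are the finite syntomic morphisms, so they are stable under base change.

Put $M(X)=\MGL\wedge X_+$. For a ring $\Lambda$, put $\Lambda[X]=H\Lambda\wedge X_+$ and $\Lambda(i)[s]=\Sigma^{s,i}H\Lambda$. We write $f_i$ and $s_i$ for effective covers and slices. Connectivity refers to the homotopy $t$-structure, in which an infinitely connective object is zero.

\subsection{Generators and relations}
The ring $\LL=\Z[a_1,a_2,\dots]$ is graded by $\deg a_i=-i$. The next theorem is proved in \cite{Ho} and \cite{Sp} away from the characteristic, and in \cite[Theorems 7.2 and 7.3]{BH} in general.

\begin{theorem}\label{HM}
Over any field, $\MGL/(a_1,a_2,\dots)\simeq H\Z$ and $s_j\MGL\simeq\Sigma^{2j,j}H\Z\otimes\LL^{-j}$.
\end{theorem}

We recall the standard consequences \cite{Sp}, \cite[\S 8]{Ho}. The module $f_j\MGL$ is a colimit of modules $\Sigma^{2i,i}\MGL$ with $i\geq j$, so it is $j$-connective. We have $\Omega^*(k)=\LL$. For smooth $X$, the group $\MGL^{2n+s,n}(X)$ vanishes if $s>0$, and $\Omega^n(X)=0$ if $n>\dim X$. The Koszul filtration on $H\Z$ therefore gives a first quadrant spectral sequence
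\[
\Tor_s^{\LL}(\MGL^{2*-t,*}(X),\Z)\Rightarrow H^{2*-s-t,*}(X,\Z).
\]
It shows that $\Omega^*(X)\otimes_\LL\Z=\CH^*(X)$ and that $\Tor_1^\LL(\Omega^*(X),\Z)$ is a subquotient of $H^{2*-1,*}(X,\Z)$. In particular, $\Omega^*(X)$ is generated over $\LL$ by $1$ and elements of positive degree. In the same way, the free theory $\CK^*$ is the $(2*,*)$-part of the effective cover of the $K$-theory spectrum, which is the connective $K$-theory of \cite{DL}.

\begin{lemma}\label{present}
For a free theory $A^*$ and $n\in\Z$, the functor $A^n$ is the direct sum of a constant functor and the cokernel of a homomorphism between direct sums of functors $\Omega^j$ with $j\geq1$.
\end{lemma}

\begin{proof}
Let $A'\subset A$ be the submodule of elements of degree less than $n$, and let $A''=A/A'$. The degree $n$ part of $\Omega^*(X)\otimes_\LL A''$ is the constant group $A^n(k)$.

We claim that $\Tor_1^\LL(\Omega^*(X),A'')$ vanishes in degree $n$. Passing to finitely generated submodules and their subquotients, we may assume that $A''$ is a cyclic group placed in one degree $\geq n$. The claim then holds because, for $q\leq0$, the group $H^{2q-1,q}(X,\Z)$ is zero and $\CH^q(X)$ is torsion free.

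Thus $A^n(X)=A^n(k)\oplus(\Omega^*(X)\otimes_\LL A')^n$. It remains to present $A'$ by free modules with generators of degree less than $n$.
\end{proof}

\section{Finite covers}

In this section $k$ is infinite.

\begin{definition}
For smooth $X$, let $\Omega^*_\lci(X)\subset\Omega^*(X)$ be the subgroup generated by the classes $[Z]$ of lci schemes projective over $X$. Its elements are called \emph{lci classes}.
\end{definition}

These subgroups are preserved by projective push-forwards and smooth pull-backs. They are $\LL$-submodules, since $\LL$ is spanned by smooth projective varieties.

Let $X$ be smooth and $Y$ smooth and projective. For a scheme $V$ projective over $X\times Y$, let $e(V)$ be the largest dimension of a fiber of $V\to X$.

\begin{lemma}\label{cut}
Let $V$ be an lci scheme projective over $X\times Y$, and $L$ a line bundle on $V$. Then $c_1(L)$ is an integral combination of the classes of effective Cartier divisors $D\subset V$ with $e(D)\leq\max(e(V)-1,0)$.
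\end{lemma}

\begin{proof}
Let $H$ be very ample on $V$. The substitution of the formal sum of $x$ and $y$ for $x$ is an $\LL[[y]]$-linear automorphism of $\LL[[x,y]]$, congruent to the identity modulo $y$. As $c_1(H)$ is nilpotent, some iterated difference of the sequence $j\mapsto c_1(L\otimes H^j)$ vanishes. So $c_1(L)$ is an integral combination of terms of this sequence with $j$ as large as we like.

For large $j$, choose a finite-dimensional space of sections of $L\otimes H^j$ that contains the products of a base point free system by all forms of degree $\dim X$ in the coordinates of an embedding given by $H$. The restriction of this space to an integral subvariety of positive dimension in a geometric fiber over $X$ has dimension greater than $\dim X$. By counting parameters (cf.\ \cite[Lemma 3.1]{KrV}), a general section vanishes on no positive-dimensional component of any fiber. It also vanishes on no component of $V$. Its zero scheme is the required divisor.
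\end{proof}

In particular, multiplication by a first Chern class preserves lci classes.

\begin{proposition}\label{finite}
Let $Z$ be an lci scheme of dimension $\dim X$, projective over $X\times Y$. Then $[Z]\in\Omega^{\dim Y}(X\times Y)$ is an integral combination of classes $[Z']$, where $Z'\to X\times Y$ is a morphism and $Z'$ is a cover of $X$.
\end{proposition}

\begin{proof}
We use induction on $e=e(Z)$. There is nothing to prove for $e=0$, so let $e\geq1$.

Embed $Z$ in $X\times Y\times\P^m$, $m\geq1$, with normal bundle $\cN_0$. Choose a line bundle $H$ on the ambient variety such that $\cN_0\otimes H$ is globally generated. It is then the pull-back of the tautological quotient bundle $\mathcal Q$ under a morphism from $Z$ to a Grassmannian $G$. Consider the embedding
\[
i:Z\hookrightarrow\Pi=X\times Y\times\P^m\times G.
\]
Its codimension $r$ equals the relative dimension of $\Pi$ over $X$. Its normal bundle $\cN$ is an extension of $\cN_0$ by $T_G|_Z$. So $\cN$ deforms over $\A^1$ to the restriction of the bundle $E=(\mathcal Q\otimes H^{-1})\oplus T_G$ on $\Pi$.

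For a bundle $E'$ of rank $r$, let $u(E')$ be the push-forward of $c_1(\cO(1))^{r-1}$ from $\P(E')$ to the base. By homotopy invariance $u(\cN)=i^*u$, where $u=u(E)\in\Omega^0(\Pi)$. The class $1-u$ vanishes wherever $E$ is trivial, so it is nilpotent. Hence $u^{-1}$ is an integral polynomial in $u$.

Let $\tau:\widetilde\Pi\to\Pi$ be the blow-up along $Z$, with exceptional divisor $D=\P(\cN)$. The scheme $\widetilde\Pi$ is lci \cite[B.8.2]{Fu}. For $\theta=c_1(\cO(D))\,c_1(\cO(-D))^{r-1}$ we have
\[
\tau_*\theta=i_*(u(\cN))=u\cdot i_*(1).
\]
Therefore $i_*(1)$ is an integral combination of the classes $u^j\tau_*\theta$, $j\geq0$.

The class $u^j\tau_*\theta$ is the push-forward of a product of $r+j(r-1)$ first Chern classes on the fiber product $V_j$ over $\Pi$ of $\widetilde\Pi$ and $j$ copies of $\P(E)$. A fiber of $\widetilde\Pi\to X$ is the union of a fiber of $\Pi\setminus Z$ and a fiber of $D$. So
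\[
e(V_j)\leq\max(r,\,e+r-1)+j(r-1)=e-1+r+j(r-1).
\]
Applying Lemma \ref{cut} to each factor in turn, we express $u^j\tau_*\theta$ through lci schemes $Z'$ of dimension $\dim X$ with $e(Z')\leq e-1$.
\end{proof}

\begin{corollary}\label{normal}
For $n\geq0$, the group $\Omega^n_\lci(X)$ is generated by the classes $\pi_*(c_1(L)^n)$, where $\pi$ is a cover of $X$ and $L$ is a line bundle on it. Lci classes of degree $n\geq0$ are preserved by all pull-backs between smooth varieties.
\end{corollary}

\begin{proof}
If $\dim Z=\dim X-n$, apply Proposition \ref{finite} to $Z\times\P^n\to X\times\P^n$, multiply by $c_1(\cO(1))^n$ and push forward to $X$. The second statement follows, since covers are stable under base change.
\end{proof}

\section{Cobordism of affine varieties}

We keep $k$ infinite until Theorem \ref{affine}. The main point is to descend lci classes from a Jouanolou device of a $\P^1$-bundle. This is done in Proposition \ref{descent}, after three geometric lemmas.

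\subsection{Reduction to affine space}
The first lemma holds over any field.

\begin{lemma}\label{retract}
Let $U\subset\A^N$ be a smooth closed subvariety. There are a vector bundle $r:\nu\to U$ and a cover $\pi:\nu\to\A^N$ such that $\pi^{-1}(U)=U\sqcup U'$, where the first summand is the zero section and $\pi$ is the identity on it.
\end{lemma}

\begin{proof}
Let $\nu$ be a complement of $T_U$ in $U\times\A^N$, and let $I$ be the ideal of its zero section. The map $\pi^0(x,v)=x+v$ is \'etale along the zero section. Choose generators $y_1,\dots,y_m$ of the algebra $\cO(\nu)$. Each $y_j$ is congruent modulo $I$ to a polynomial $q_j(\pi^0)$ in the coordinates of $\pi^0$. Put $g_j=(y_j-q_j(\pi^0))^2\in I^2$. Then $\cO(\nu)$ is finite over $k[\pi^0_1,\dots,\pi^0_N,g_1,\dots,g_m]$.

If $m>0$, these elements are algebraically dependent. Nagata's substitution, which subtracts a suitable positive power of $g_m$ from each of the other elements, makes $g_m$ integral over the resulting $N+m-1$ elements. It changes nothing modulo $I^2$. After $m$ steps we get a finite morphism $\pi:\nu\to\A^N$ congruent to $\pi^0$ modulo $I^2$. The zero section is a section of $\pi^{-1}(U)\to U$ along which this morphism is \'etale. Hence it is open and closed.
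\end{proof}

The next lemma says that a cycle on a vector bundle becomes a principal divisor after adding a cycle that comes from the base.

\begin{lemma}\label{principal}
Let $J$ be a smooth affine variety, and $J_0\subset J$ an open subset which is a vector bundle over a smooth affine variety $U$. For $n\geq1$, the group $\Omega^n_\lci(J)$ is generated by the classes of lci schemes $Z$, finite over $J$, with the following property. There are lci schemes $Z_1$ and $V$, finite over $U$ and $J_0$ respectively, a nonzerodivisor $t\in\cO(V)$, and an isomorphism over $J_0$
\[
\{t=0\}\simeq Z_{J_0}\sqcup(Z_1\times_UJ_0).
\]
\end{lemma}

\begin{proof}
Embed $U$ in $\A^N$ and apply Lemma \ref{retract}. Choose $\delta\in\cO(\nu)$ equal to $1$ on $U$ and to $0$ on $U'$. Realize $J_0$ as a direct summand of $U\times\A^m$, with projection $\rho$. Define
\[
\mu:\nu\times\A^m\to J,\quad \mu(y,w)=\rho(r(y),\delta(y)w),
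\]
and let $\mu_0:U'\to J$ be given by $\mu_0(y)=\mu(y,0)$.

By Corollary \ref{normal}, it suffices to treat the push-forward of $c_1(L)^n$ from a cover $J'\to J$. The scheme $J'$ and its base changes along $\mu$ and $\mu_0$ are Cohen--Macaulay. Since $J'$ is affine, $L$ has a section that is nonzero at any given finite set of points. So there are $n$ sections of $L$ whose zero scheme $Z\subset J'$ has the expected dimension and keeps this property after both base changes. Let $\Xi$ and $Z_1$ be the base changes of $Z$ along $\mu$ and $\mu_0$. They are lci schemes. Through $\pi$ we get finite morphisms $\xi:\Xi\to\A^N\times\A^m$ and $Z_1\to U$. By the choice of $\delta$,
\[
\xi^{-1}(J_0)=Z_{J_0}\sqcup(Z_1\times_UJ_0).
\]

For a general vector $v\in\A^{N+m}$ put
\[
V=\{(x,z,t)\in J_0\times\Xi\times\A^1\ |\ x+tv=\xi(z)\}.
\]
Since $n\geq1$, the image of $\xi$ is a proper closed subset, so $\Xi$ is finite over the quotient of $\A^{N+m}$ by the line spanned by $v$. Hence $V$ is finite over $J_0$. The subscheme $\{t=0\}$ is $\xi^{-1}(J_0)$, of dimension $\dim J-n$. The subscheme $\{t\neq0\}$ is a general fiber of the map $(x,z,t)\mapsto(\xi(z)-x)/t$, so its dimension is at most $\dim J-n+1$. This is the expected dimension of $V$. Thus $V$ is lci and $t$ is a nonzerodivisor.
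\end{proof}

\subsection{Compactification}

\begin{lemma}\label{compactify}
Let $C$ be a $\P^1$-bundle over a smooth affine variety, $D\subset C$ a section and $U=C\setminus D$. Let $Z$ be an lci scheme finite over $U$. Then there is an lci scheme $Z^+$, projective over $C$ and with no component over $D$, such that $Z^+_U=Z\sqcup Z'$ for some $Z'$. Moreover, $Z^+$ has an ample line bundle that is trivial on $Z$.
\end{lemma}

\begin{proof}
Embed $Z$ in $U\times\P^m$. As $Z$ is affine, the normal bundle is the pull-back of the quotient bundle $\mathcal Q$ under a morphism from $Z$ to a Grassmannian $G$. Let $H_1$ be ample on $C\times\P^m\times G$. Choose $Z\to\P^{m'}$ such that $\cO(1)$ pulls back to $H_1^{-1}|_Z$. Put
\[
\Pi=C\times\P^m\times G\times\P^{m'},\quad H=H_1\otimes\cO(1),\quad E=\mathcal Q\oplus T_G\oplus T_{\P^{m'}}.
\]
Then $H$ is ample and trivial on $Z$. The scheme $Z$ is closed in $\Pi_U$, and its normal bundle $\cN$ is isomorphic to $E|_Z$.

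Let $I$ be the ideal of the closure $\overline Z\subset\Pi$. Take $a$ so large that $I^2\otimes E\otimes H^a$ is globally generated and has no $H^1$ on $\Pi_U$. An isomorphism $\cN\simeq(E\otimes H^a)|_Z$ lifts to a section of $I\otimes E\otimes H^a$ on $\Pi_U$. For large $b$, it extends to a section of $I\otimes E\otimes H^a(bD)$ on $\Pi$. Since $D$ is ample on $C$, we may assume that $I^2\otimes E\otimes H^a(bD)$ is generated by a finite-dimensional space of sections. Add a general element of this space to our section, and let $Z^+$ be the zero scheme of the sum.

By Nakayama's lemma, $Z^+$ coincides with $Z$ near $Z$. Outside $\overline Z$ the section is general, so its zero scheme has the expected dimension both in $\Pi$ and in $\Pi_D$. Also $\dim(\overline Z\cap\Pi_D)<\dim Z$. Hence $Z^+$ has the expected dimension and has no component over $D$.
\end{proof}

\begin{proposition}\label{descent}
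Let $L$ be a line bundle on a smooth affine variety $S$, and let $C=\P(L\oplus\cO)$. Let $J$ be the affine variety $(C\times_SC)\setminus\Delta$, and let $q:C\times_SC\to C$ be the first projection. If $\alpha\in\Omega^n(C)$, $n\geq1$, and $q^*\alpha|_J$ is an lci class, then so is $\alpha$.
\end{proposition}

\begin{proof}
Write $0$ and $\infty$ for the two standard sections of $p:C\to S$. Put
\[
U=C\setminus\infty,\qquad \overline J_0=U\times_SC,\qquad J_0=J\cap\overline J_0,\qquad O=J\cup\overline J_0.
\]
The variety $J_0$ is the complement of the section $\Delta$ in the $\P^1$-bundle $\overline J_0\to U$. It contains the section $U\times_S\infty$, so it is a line bundle over $U$. The open set $O$ is the complement of $(\infty,\infty)$ in $C\times_SC$.

We claim that every lci class of degree $n$ on $J$ extends to an lci class on $O$. It suffices to treat $[Z]$ with $Z$, $Z_1$, $V$, $t$ as in Lemma \ref{principal}. Lemma \ref{compactify} gives $Z_1^+\to C$ and $V^+\to\overline J_0$, which restrict to $Z_1\sqcup Z_1'$ over $U$ and to $V\sqcup V'$ over $J_0$. The function $(t,1)$ on $V\sqcup V'$ extends to a section of $\cO(b\Delta)$ on $V^+$ for large $b$. Its zero scheme $Z_2$ is a Cartier divisor, since $V^+$ has no component over $\Delta$. Consider the lci schemes
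\[
Z\sqcup(Z_1^+\times_CJ)\ \text{ over } J,\qquad Z_2\sqcup(Z_1'\times_U\overline J_0)\ \text{ over }\overline J_0.
\]
Over $J_0$ both are $Z_{J_0}\sqcup(Z_1\times_UJ_0)\sqcup(Z_1'\times_UJ_0)$. So they glue to an lci scheme $Z_3$, proper over $O$. The ample bundles of Lemma \ref{compactify} are trivial on $Z_1$ and on $V$. Together with the trivial bundle on $Z$, they glue to a relatively ample bundle on $Z_3$. Thus $Z_3$ is projective over $O$, and $[Z_3]-q^*[Z_1^+]$ extends $[Z]$. This proves the claim.

Let $\beta\in\Omega^n_\lci(O)$ extend $q^*\alpha|_J$. The complement of $J$ in $O$ is $\Delta\cap O\simeq U$, a line bundle over $S$. By localization, $\beta=q^*\alpha+\Delta_*\gamma$ for a class $\gamma$ that comes from $S$. The subvarieties $C\times_S0$ and $0\times_SC$ lie in $O$, and each meets $\Delta$ transversally along $(0,0)$. The restrictions of $\beta$ to them are
\[
\alpha+0_*\gamma\qquad\text{and}\qquad p^*0^*\alpha+0_*\gamma.
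\]
Both are lci classes by Corollary \ref{normal}. So is $0^*\alpha$, which is the restriction of $q^*\alpha|_J$ to the section $(0,\infty)$. Hence $\alpha$ is an lci class.
\end{proof}

\subsection{Generation by covers}

\begin{theorem}\label{affine}
Let $X$ be a smooth affine variety over any field.
\begin{enumerate}
\item For $n\geq0$, the group $\Omega^n(X)$ is generated by the classes $\pi_*(c_1(L)^n)$, where $\pi$ is a cover of $X$.
\item Let $Y$ be a product of projective spaces with a rational point $y_0$. Every class in $\Omega^{\dim Y}(X\times Y)$ has the form $[Z]-d\,[X\times y_0]$, where $d\in\Z$ and $Z$ is a cover of $X$ with a morphism to $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $k$ is infinite. We show that $\Omega^*(X)=\Omega^*_\lci(X)$. It is enough to consider classes of positive degree. Call a class of positive degree on a smooth variety $T$ \emph{admissible} if its pull-back to every smooth affine variety over $T$ is an lci class. By Corollary \ref{normal}, this can be tested on a Jouanolou device of $T$. As long as the degree stays positive, admissibility is preserved by pull-backs and by multiplication by elements of $\LL$ and first Chern classes.

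\smallskip
\noindent\emph{Step 1: a projective push-forward of an admissible class is admissible, if its degree is positive.} For a closed embedding, test on a Jouanolou device of the target. For a bundle $\P(L\oplus\cO)$, use Proposition \ref{descent} and base change. It remains to treat $T\times\P^N\to T$. The blow-up $b$ of a point of $\P^N$ is the bundle $\P(\cO(1)\oplus\cO)$ over $\P^{N-1}$. The class $b_*(1)$ has an inverse $w\in\Omega^0(\P^N)$, which is a polynomial in $c_1(\cO(1))$ over $\LL$. Since $\alpha=b_*b^*(w\alpha)$, we conclude by induction on $N$.

\smallskip
\noindent\emph{Step 2: for a morphism $\varphi:T\to S^{2m,m}$ in the unstable motivic homotopy category, $m\geq1$, the pull-back of the generator $\theta\in\Omega^m(S^{2m,m})$ is admissible.} The sphere is equivalent to the affine quadric $Q_{2m}$ given by $\sum x_iy_i=z(1-z)$. The complement of the subvariety $\{x=0,\ z=0\}$ in $Q_{2m}$ is $\A^1$-contractible \cite{ADF}. So all classes on $Q_{2m}$ are lci classes. On a smooth affine variety, $\varphi$ is represented by a morphism of varieties to $Q_{2m}$, by \cite{AHW} and \cite{As}. Now apply Corollary \ref{normal}.

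\smallskip
\noindent\emph{Step 3: every $\alpha\in\Omega^n(X)$, $n\geq1$, is admissible.} By compactness, $\alpha$ factors through a Tate twist of the Thom spectrum of the tautological subbundle $\mathcal S$ on a Grassmannian $G$. By Atiyah duality \cite{Ri}, the dual of this spectrum is a twist of the Thom spectrum of $-\mathcal S-T_G$. Up to a trivial summand, this virtual bundle is a vector bundle $E$, since $\mathcal S$ is a subbundle and $T_G$ is a quotient of a trivial bundle. Thus there is a stable map
\[
\varphi:X_+\wedge\Th(E)\to S^{2m,m}
\]
such that $\alpha$ is the slant product of $\varphi^*\theta$ with a class in $\MGL_{2*,*}(\Th(E))$. After adding a trivial bundle to $E$ and increasing $m$, we may assume that $\varphi$ is an unstable map.

Let $F$ be the pull-back of $\P(E\oplus\cO)$ to the full flag variety over $G$. The map $F_+\to\Th(E)$ is surjective on $\MGL_{2*,*}$. By Poincar\'e duality,
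\[
\alpha=\pr_*(\varphi^*\theta\cdot z),\qquad \pr:X\times F\to X,
\]
for some $z\in\Omega^*(F)$. This ring is generated over $\LL$ by first Chern classes. So $\alpha$ is admissible by Steps 1 and 2. As $X$ is affine, $\alpha$ is an lci class.

\smallskip
Now (1) follows from Corollary \ref{normal}. By the projective bundle formula, all classes on $X\times Y$ are lci classes. So Proposition \ref{finite} shows that $\Omega^{\dim Y}(X\times Y)$ is generated by covers of $X$.

If $k$ is finite, apply these two statements over the $\Z_\ell$-extension of $k$, descend to a finite subextension, and push forward to $k$. This shows that a power of $\ell$ times a given class lies in the required subgroup. Two different primes $\ell$ give the result.

It remains to remove the negative terms in (2). Let $Z$ be a cover of $X$ with a morphism to $Y$, and apply Lemma \ref{retract} to $U=X$. The scheme $\nu\times_XZ$ is a cover of $\A^N$ with a morphism to $Y$. Its class lies in $\Omega^{\dim Y}(\A^N\times Y)=\Z\cdot[\A^N\times y_0]$. Its restriction to $X$ is $Z\sqcup Z'$ for a cover $Z'$. Hence $-[Z]=[Z']-d\,[X\times y_0]$ for some $d$.
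\end{proof}

\section{The motive of the Hilbert schemes}

Fix a product of projective spaces $Y$ with a coordinate point $y_0$. Put
\[
\cW(X)=\ker\big(\deg:\Omega^{\dim Y}(X\times Y)\to\Z\big),\qquad W=\Omega^\infty f_1M(Y),
\]
where $\Omega^\infty$ is the infinite $\P^1$-loop space. By duality $\cW(X)=[X,W]$. The module $M(Y)$ is a sum of modules $\Sigma^{2j,j}\MGL$, one for each monomial of degree $j$ in $\CH^*(Y)$. So any finite direct sum of functors $\Omega^j$, $j\geq1$, is a direct summand of $\cW$ for a suitable $Y$.

\subsection{Universal classes}
Let $\cH_d$ classify the finite syntomic subschemes $Z\subset\A^d\times\A^d$ of degree $d$, together with a morphism $Z\to Y$. It is a Weil restriction of $Y$ over the local complete intersection locus of a Hilbert scheme. So it is smooth and quasi-projective over $\Z$. Adding the point $(0,\dots,0,1;0,\dots,0)$, mapped to $y_0$, defines a morphism $\cH_d\to\cH_{d+1}$. The universal families $\mathcal Z_d$ give compatible classes
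\[
\iota_d=[\mathcal Z_d]-d\,[\cH_d\times y_0]\in\cW(\cH_d).
\]
A cover of an affine variety embeds in a trivial vector bundle. So Theorem \ref{affine}(2) can be restated as follows.

\begin{corollary}\label{universal}
If $X$ is smooth and affine, every class in $\cW(X)$ is $f^*\iota_d$ for some $d$ and some morphism $f:X\to\cH_d$.
\end{corollary}

In the rest of this section the proofs are given over the prime field. The space $W$ commutes with the essentially smooth base change to $k$ \cite[Appendix A]{Ho}, so Proposition \ref{model}, Lemma \ref{gamma} and Theorem \ref{purity} then hold over $k$.

\begin{proposition}\label{model}
There are compatible classes $\varepsilon_d\in\cW(\cH_d)$ that induce an equivalence $\colim_d\Sigma^\infty\cH_{d+}\simeq\Sigma^\infty W_+$. The class $f^*\varepsilon_d$ depends only on the cover classified by $f$ and its morphism to $Y$, and it is additive under disjoint union.
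\end{proposition}

\begin{proof}
For $Y$ a point this follows from \cite[Theorem 1.2]{BEHKSY}. We check that the proof extends. Let $\mathcal F$ be the stack of covers with a morphism to $Y$, a commutative monoid under disjoint union. By \cite[\S 4.1]{EHKSY}, the motivic localization of its group completion is $\Omega^\infty M(Y)=\Z\times W$. Let $\mathcal F_\infty$ be the colimit of the components $\mathcal F_d$ along the addition of a point mapped to $y_0$. The map $\colim\cH_d\to\mathcal F_\infty$ is a motivic equivalence, because the spaces of embeddings in $\A^\infty$ are $\A^1$-contractible on affine schemes \cite[Lemma 3.5.1]{EHKSY}.

Over a field, any morphism from a finite scheme to $Y$ is joined to the constant one by a chain of $\A^1$-homotopies. So the motivic localization of $\mathcal F_\infty$ is connected, by the case of a point \cite[Proposition 4.1]{BEHKSY}. As in \cite[Corollary 4.2]{BEHKSY}, the group completion theorem now shows that its map to $W$ is acyclic. Hence this map is a stable equivalence.
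\end{proof}

One expects that $\varepsilon_d=\iota_d$, but the following statement is enough for us.

\begin{lemma}\label{gamma}
There is an automorphism $\Gamma$ of the restriction of $\cW$ to $\Proj$ such that $\Gamma(f^*\varepsilon_d)=f^*\iota_d$ for all $P$ in $\Proj$ and all $f:\widetilde P\to\cH_d$. Every class in $\cW(P)=\cW(\widetilde P)$ has the form $f^*\varepsilon_d$.
\end{lemma}

\begin{proof}
By Proposition \ref{model} and the Milnor sequence, the classes $\iota_d$ are restrictions of a map $\Sigma^\infty W_+\to f_1M(Y)$. It defines an operation $\Gamma:\cW\to\cW$ with $\Gamma(\varepsilon_d)=\iota_d$. The difference $\Gamma(\beta+\beta')-\Gamma(\beta)-\Gamma(\beta')$ is the pull-back of a class on $W\times W$. This class vanishes on each $\cH_d\times\cH_d$, because $\varepsilon$ and $\iota$ are both additive under disjoint union. A map from a smooth variety to $W\times W$ factors stably through some $\cH_d\times\cH_d$. Hence $\Gamma$ is additive.

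By Corollary \ref{universal}, $\Gamma$ is surjective on the finitely generated group $\cW(\widetilde P)$, so it is bijective. Given $\beta$, write $\Gamma(\beta)=f^*\iota_d$. Then $\beta=f^*\varepsilon_d$.
\end{proof}

\subsection{Transformations}
Write $\Omega_*(P)=\MGL_{2*,*}(P)$, and consider the graded $\LL$-module
\[
R=\colim_{(P,\beta)}\Omega_*(P),
\]
where the colimit is over the category of pairs $P\in\Proj$, $\beta\in\cW(P)$. It does not depend on $k$. The transformations $\cW\to\CH^i$ are the homomorphisms $(R\otimes_\LL\Z)_i\to\Z$.

Let $S_\omega:\Omega^*\to\CH^{*+|\omega|}$ be the characteristic number operation for a partition $\omega$. It takes $[f:Z\to T]$ to $f_*c_\omega(-T_f)$. For a monomial $y\in\CH^*(Y)$, put $\lambda_{\omega,y}(\beta)=\pr_*(S_\omega(\beta)\cdot y)\in\CH^*(X)$, where $\beta\in\cW(X)$.

\begin{proposition}\label{topology}
The $\LL$-module $R$ is free, with finitely many generators in each degree and none in negative degrees. Every transformation $\cW\to\CH^i\otimes\Q$ is a polynomial in the $\lambda_{\omega,y}$.
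\end{proposition}

\begin{proof}
Let $W^{\mathrm{top}}$ be the identity component of $\Omega^\infty(\MU\wedge Y(\mathbb C)_+)$. The canonical map $R\to\MU_*(W^{\mathrm{top}})$ is an isomorphism. This is the theorem of Ravenel and Wilson \cite{RW} in the form given to it by Kashiwabara \cite{Ka}. The integral homology of $W^{\mathrm{top}}$ is even, torsion free and of finite type \cite{Wi}. Its rational cohomology is the polynomial ring on the classes $\lambda_{\omega,y}$ of positive degree.
\end{proof}

For a cohomology class $g$ on $W$ and $\beta\in\cW(X)$, we write $g(\beta)$ for the pull-back of $g$ along $\beta$.

\begin{lemma}\label{special}
Every transformation $\rho:\cW\to\CH^i$ is induced by a class in $H^{2i,i}(W,\Z)$.
\end{lemma}

\begin{proof}
Put $\rho'=\rho\circ\Gamma^{-1}$. The functor $\cW$ is a direct summand of a component of the free theory $X\mapsto\Omega^*(X\times Y)$. So, by \cite[Theorem 5.1]{Vi2}, $\rho'$ extends to an operation over $\Q$. We get compatible classes $\rho'(\iota_d)\in\CH^i(\cH_{d,\Q})$. If $k=\Q$, call them $g_d$. If $k=\F_p$, let $g_d\in\CH^i(\cH_{d,k})$ be their specializations \cite[\S 20.3]{Fu}, which are again compatible.

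By Proposition \ref{topology}, $\rho'$ is a polynomial $\Theta(\lambda)$ with rational coefficients. By the uniqueness part of Vishik's theorem, $\rho'(\iota_d)=\Theta(\lambda(\iota_d))$ in $\CH^i(\cH_{d,\Q})\otimes\Q$. Each $\lambda_{\omega,y}(\iota_d)$ of positive degree is the push-forward from $\mathcal Z_d$ of a polynomial in Chern classes of bundles defined over $\Z$. So it commutes with specialization, and $g_d=\Theta(\lambda(\iota_d))$ holds rationally over $k$ too.

Since $\CH^*(P)$ is torsion free, for any $f:\widetilde P\to\cH_d$ over $k$ we get
\[
f^*g_d=\rho'(f^*\iota_d)=\rho(f^*\varepsilon_d).
\]
By Proposition \ref{model}, there is a class $g$ on $W$ with $g(\varepsilon_d)=g_d$ for all $d$. It induces $\rho$, by Lemma \ref{gamma}.
\end{proof}

\subsection{Purity}
The smoothness of $\cH_d$ bounds the weights of the motive of $W$ from one side. The bound from the other side comes from the Eilenberg--Mac Lane spaces $K_j=K(\Z(j),2j)$.

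\begin{theorem}\label{EM}
Let $\Lambda$ be $\Q$ or $\F_\ell$ for any prime $\ell$, and let $j\geq1$. The reduced motive $H\Lambda\wedge K_j$ lies in the closure under colimits and extensions of the objects $\Lambda(i)[2i]$, $i\geq j$.
\end{theorem}

If the characteristic exponent of $k$ is invertible in $\Lambda$, this is due to Voevodsky \cite[Corollary 3.28]{Vo} and to Hoyois, Kelly and {\O}stv{\ae}r \cite[Theorem 3.2]{HKO}. For $\Lambda=\F_p$ in characteristic $p$, it is part of the computation of these motives in \cite{BH}. There the $p$-localization of $K_j$ is identified with the $j$-th normed extended power of that of $K_1=\P^\infty$ \cite[Theorem 1.6]{BH}. Normed powers of cellular $H\F_p$-modules are identified there with derived symmetric powers, and these preserve the stated bound.

Let $\Lambda$ be a prime field. Let $\cD_m$ be the class of $H\Lambda$-modules that are $m$-effective and $m$-connective. Let $\cE_m$ be the closure under colimits and extensions of $\cD_m$ and the objects $\Lambda(i)[2i]$, $i\geq0$. Put $V_j=\Omega^\infty(f_1M(Y)/f_{j+1}M(Y))$.

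\begin{lemma}\label{weights}
The fiber of $\Lambda[W]\to\Lambda[V_j]$ lies in $\cD_{j+1}$. The module $\Lambda[W]$ lies in $\cE_m$ for every $m$.
\end{lemma}

\begin{proof}
The spaces $V_j$ are connected, and $V_0$ is a point. By Theorem \ref{HM}, $V_{j-1}$ is the homotopy quotient of $V_j$ by a finite product $K$ of copies of $K_j$. Let $\overline K$ be the reduced motive of $K$. The skeletal filtration of the bar construction shows that the fiber of $\Lambda[V_j]\to\Lambda[V_{j-1}]$ is built by colimits and extensions from the modules
\[
\Lambda[V_j]\otimes\overline K^{\otimes s}[s-1],\qquad s\geq1.
\]
By Theorem \ref{EM}, this fiber is $j$-effective, and it lies in $\cE_{m+1}$ if $\Lambda[V_j]$ lies in $\cE_m$. Clearly $\Lambda[V_j]\in\cE_0$. By induction on $j$ and then on $m$, we get $\Lambda[V_j]\in\cE_m$ for all $j$ and $m$.

Let $F_j$ be the fiber of $\Lambda[W]\to\Lambda[V_j]$. It is $(j+1)$-connective, because the fiber of $W\to V_j$ is. By the above, $F_j/f_{j+1}F_j\simeq F_{j'}/f_{j+1}F_{j'}$ for all $j'\geq j$. The functor $f_{j+1}$ preserves connectivity \cite[Proposition 4]{Ba}. So this object is infinitely connective, hence zero. Thus $F_j\in\cD_{j+1}$, and $\Lambda[W]\in\cE_{j+1}$.
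\end{proof}

\begin{lemma}\label{bounded}
For each $i\geq0$ there is an integer $n_i>0$ with the following property. Let $\Lambda$ be any commutative ring, and let $g\in H^{2i,i}(W,\Lambda)$ induce the zero transformation. Then $n_i\,g(\beta)=0$ for all smooth $X$ and all $\beta\in\cW(X)$.
\end{lemma}

\begin{proof}
Since Lemma \ref{weights} holds for all prime fields, the fiber of $\Z[W]\to\Z[V_j]$ is $(j+1)$-effective. For $j=i$ this shows that $g$ comes from $V_i$. So $g(\beta)$ does not change if we alter the components of $\beta$ by elements of $\sum_{j>i}\LL\cdot\Omega^j(X)$.

For $j\geq1$, the group $(j-1)!\CH^j(X)$ consists of integral polynomials in Chern classes \cite[Example 15.3.1]{Fu}. Put $N=\prod_{1\leq j\leq i}(j-1)!$. As $\Omega^*\otimes_\LL\Z=\CH^*$, the components of $N\beta$ are polynomials over $\LL$ in Chern classes, modulo $\sum_{j>i}\LL\cdot\Omega^j(X)$. On a Jouanolou device of a suitable iterated flag bundle over $X$, these polynomials are pulled back from an object of $\Proj$. The pull-back to this variety is injective on $\CH^i\otimes\Lambda$. Hence $g(bN\beta)=0$ for all $b\in\Z$.

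The reduced motive of $W$ is $1$-effective, so the smash product of more than $i$ copies of $W$ has no cohomology of weight $i$. Therefore the cross effects of $g$ of order greater than $i$ vanish, and
\[
g(m\beta)=\sum_{a=1}^{i}\binom{m}{a}c_a\qquad(m\geq0)
\]
for some classes $c_a$. The $i\times i$ matrix with entries $\binom{bN}{a}$, $1\leq a,b\leq i$, is nonsingular. The absolute value $n_i$ of its determinant kills all $c_a$, and so kills $g(\beta)$.
\end{proof}

Choose a homogeneous basis of $R$, and let $T=\bigoplus_aT_a$ be the corresponding sum of modules $T_a=\Sigma^{2d_a,d_a}\MGL$. The tautological map $R\to\MGL_{2*,*}(W)$ defines a morphism $\Phi:T\to M(W)$. For each $\beta\in\cW(P)$, the induced map $M(P)\to M(W)$ factors through $\Phi$.

\begin{theorem}\label{purity}
The morphism $\Phi:T\to M(W)$ is an equivalence.
\end{theorem}

\begin{proof}
Let $C$ be the cofiber of $\Phi\otimes_{\MGL}H\Z$. Apply Lemma \ref{special} to the dual basis of $R\otimes_\LL\Z$. The sum of the modules $\Z(d_a)[2d_a]$ is also their product, by Proposition \ref{topology}. So the resulting classes give a retraction of $\Phi\otimes_{\MGL}H\Z$, and $C$ is a direct summand of $\Z[W]$. In particular, $C\otimes\Lambda\in\cE_m$ for all $m$ and all prime fields $\Lambda$.

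We show by induction that $C$ is $i$-effective for all $i$. This is clear for $i=0$. Suppose that $C$ is $i$-effective. For a prime field $\Lambda$, the slice $s_iC\otimes\Lambda$ is a sum of objects $\Lambda(i)[2i+s]$ with $s\geq0$, because $C\otimes\Lambda\in\cE_{i+1}$. It follows that $s_iC$ lies in the localizing subcategory generated by $\Z(i)$, which is the derived category of abelian groups. Thus $s_iC=A(i)[2i]$ for a complex $A$ such that $A\otimes\Lambda$ has no homology in negative degrees. Here and below tensor products are derived.

Now let $\Lambda$ be $\Q$ or $\Z/\ell^m$. This ring is self-injective, and again $A\otimes\Lambda$ has no negative homology. A linear form $u:H_s(A\otimes\Lambda)\to\Lambda$ defines a class
\[
g_u:\Lambda[W]\to C\otimes\Lambda\to s_iC\otimes\Lambda\to\Lambda(i)[2i+s].
\]
We claim that $u=0$ if $g_u(\varepsilon_d)=0$ for all $d$. Indeed, by Proposition \ref{model}, $g_u$ then vanishes on every compact module mapping to $C\otimes\Lambda$. Write $C\otimes\Lambda$ as a filtered colimit of compact $i$-effective modules $C'$. A map $C'\to\Lambda(i)[2i+s]$ factors uniquely through $s_iC'$, so $g_u$ is zero on every $s_iC'$. Each element of $H_s(A\otimes\Lambda)$ comes from some $s_iC'$, which proves the claim.

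For $s>0$ we have $H^{2i+s,i}(\cH_d,\Lambda)=0$, since $\cH_d$ is smooth. So $u=0$, and $A\otimes\Lambda$ is a module in degree $0$. For $s=0$, the class $g_u$ induces the zero transformation, since it vanishes on the image of $\Phi$. By Lemma \ref{bounded} and the claim, $n_iu=0$. Hence $n_i$ kills $A\otimes\Lambda$.

It follows that $A\otimes\Q=0$. The $\Z/\ell^m$-module $A\otimes\Z/\ell^m$ is free, because its derived reduction modulo $\ell$ is concentrated in degree $0$. For large $m$ it must therefore vanish, and so $A\otimes\F_\ell=0$. Thus $A=0$, and $C$ is $(i+1)$-effective.

The functor $f_m$ takes $\cE_m$ to $\cD_m$. So, for each prime field $\Lambda$, the module $C\otimes\Lambda=f_m(C\otimes\Lambda)$ is $m$-connective for all $m$. Hence $C=0$. The cofiber $C_1$ of $\Phi$ is connective and now satisfies $C_1\simeq f_1\MGL\otimes_{\MGL}C_1$. Since $f_1\MGL$ is $1$-connective, $C_1=0$.
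\end{proof}

\section{Operations}

\subsection{The classification}

\begin{definition}
A functor $B$ on $\smk$ is \emph{motivic} if $B(X)=B(M(X))$ for an additive contravariant functor, also denoted $B$, from the homotopy category of compact $\MGL$-modules to abelian groups.
\end{definition}

The functors $E^{a,b}$ for an $\MGL$-module $E$ are motivic. So are the components of free theories, by the rule $N\mapsto\MGL^{2*,*}(N)\otimes_\LL A$, and direct sums of these functors.

\begin{theorem}\label{main}
Let $k$ be any field, $A^*$ a free theory, $n\in\Z$, and $B$ a motivic functor. Restriction to $\Proj$ is a bijection from the set of operations $A^n\to B$ to the set of transformations $A^n\to B$.
\end{theorem}

\begin{proof}
The class of set-valued functors that can replace $A^n$ in the statement is closed under colimits and retracts. By Lemma \ref{present}, $A^n$ is obtained from finite direct sums of functors $\Omega^j$, $j\geq1$, by filtered colimits, a reflexive coequalizer and a disjoint union. These finite sums are retracts of functors $\cW$. So we may replace $A^n$ by $\cW$. We identify $M(W)$ with $\bigoplus T_a$ by Theorem \ref{purity}.

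\smallskip
\noindent\emph{Existence.} Let $B_*$ be the graded $\LL$-module formed by the groups $B(\Sigma^{2j,j}\MGL)$. For $P$ in $\Proj$, the module $M(P)$ is a finite sum of modules $\Sigma^{2j,j}\MGL$, so $B(P)=\Hom_\LL(\Omega_*(P),B_*)$. Hence the set of transformations $\cW\to B$ is
\[
\Hom_\LL(R,B_*)=\prod_aB(T_a).
\]
Let $(b_a)$ be an element of this product. A class $\beta\in\cW(X)$ gives a morphism $M(X)\to M(W)$. Since $M(X)$ is compact, only finitely many of its components $\beta_a:M(X)\to T_a$ are nonzero. The rule $\beta\mapsto\sum_a\beta_a^*(b_a)$ is an operation, and it restricts to the given transformation.

\smallskip
\noindent\emph{Uniqueness.} Let $G:\cW\to B$ be an operation that vanishes on $\Proj$. It then vanishes on the Jouanolou devices $\widetilde P$. To prove that $G=0$ it is enough to consider affine varieties. By Corollary \ref{universal}, we only have to show that $G(\iota_d)=0$ for all $d$.

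The morphism $M(\cH_d)\to M(W)$ given by $\varepsilon_d$ factors through a finite sum of modules $T_a$. By the definition of $R$ and Lemma \ref{gamma}, each inclusion $T_a\to M(W)$ is a finite sum of composites
\[
T_a\to M(\widetilde P)\xrightarrow{f}M(\cH_{d'})\to M(W),
\]
where $f$ is a morphism of varieties. We may take a common $d'\geq d$. Thus we obtain a composite
\[
M(\cH_d)\to\bigoplus_jM(\widetilde P_j)\xrightarrow{(f_j)}M(\cH_{d'}),
\]
with finitely many $j$, which agrees with the transition map after passing to $M(W)$. We have $M(W)=\colim M(\cH_{d'})$, and $M(\cH_d)$ is compact. So the two maps are equal once $d'$ is large. Therefore $G(\iota_d)$, the restriction of $G(\iota_{d'})$, is induced from the classes $f_j^*G(\iota_{d'})=G(f_j^*\iota_{d'})$. These vanish.
\end{proof}

\begin{remark}
In characteristic zero, Vishik allows as a target any oriented theory that satisfies his axioms. We do not treat targets of that generality, since we use the functoriality of $B$ for the motives of open varieties.
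\end{remark}

\subsection{Independence of the field}
A direct sum of components of free theories is again a component of a free theory. So Theorem \ref{main} also covers operations in several variables and operations that do not respect the grading. In particular, additivity, linearity and multiplicativity of an operation can be tested on $\Proj$.

\begin{corollary}\label{independent}
The operations between two given free theories over $k$ are in canonical bijection with those over $\Q$. The bijection respects sums, products and compositions, and it preserves additive and multiplicative operations. Any identity between operations that holds over $\Q$ holds over $k$.
\end{corollary}

For example, the Adams operations $\Psi_m$ of \cite{Vi1} act on algebraic cobordism over every field, for all $m\in\Z$. The symmetric operations of \cite{Vi3} exist for all primes, including the characteristic, and so do the Chern classes of \cite{Se}.

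For representable targets, the proof of Theorem \ref{main} identifies the operations $\cW\to E^{a,b}$ with $E^{a,b}(W)$. Passing to a retract, we get:

\begin{corollary}
Let $n\geq1$ and let $E$ be an $\MGL$-module. Every operation $\Omega^n\to E^{a,b}$ is induced by a unique homotopy class of maps of motivic spaces $\Omega^\infty\Sigma^{2n,n}\MGL\to\Omega^\infty\Sigma^{a,b}E$.
\end{corollary}

\subsection{Operations in connective $K$-theory}
The desuspension of an additive operation $G$ is characterized by the identity
\[
G(\alpha\cdot h)=(\Sigma^{-1}G)(\alpha)\cdot h
\]
on $X\times\P^1$, where $h=c_1(\cO(1))$. So the bijection of Corollary \ref{independent} commutes with desuspension. Combining it with the results of \cite{MV} over $\Q$, we obtain:

\begin{corollary}
Let $k$ be any field and $n\geq1$.
\begin{enumerate}
\item There is an isomorphism $x\widehat\Z[[x]]\simeq\Op^{n,n}_{\widehat\Z}$ that takes $(1-x)^m-1$ to $\Psi_m$.
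\item There is an exact sequence $0\to x\Z[[x]]\to\Op^{n,n}_\Z\to(\widehat\Z/\Z)^{n-1}\to0$.
\item The stable multiplicative operations on $\CK^*\otimes\widehat\Z$ form a group isomorphic to $\widehat\Z^\times$. They topologically generate the stable additive operations of degree $0$.
\end{enumerate}
\end{corollary}

\end{document}
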